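\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}
\renewcommand{\labelenumi}{(\roman{enumi})}

\swapnumbers
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{reminder}[defi]{Reminder}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{lemmadefi}[defi]{Lemma/Definition}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{propdefi}[defi]{Proposition/Definition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{example}[defi]{Example}

\title{On the Stable Irrationality of Fermat Hypersurfaces}
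\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $m\geq5$, let $p$ be a prime factor of $m$, and let $p^a$ be the largest power of $p$ dividing $m$. We prove that the complex Fermat hypersurface $x_1^m+\ldots+x_n^m=0$ has no integral decomposition of the diagonal if $m<n\leq m+m/p+\ldots+m/p^a$. These Fano varieties are therefore neither stably rational nor retract rational. The same holds for the Fermat quartic fivefold. The proof uses a $p$-adic model defined by a single equation in Witt vectors, together with a version of Totaro's obstruction that needs no resolution of singularities.
\end{abstract}

\maketitle

\section*{Introduction}

Many general conjectures on algebraic cycles were first tried out on the \emph{Fermat hypersurface} $X^m_n\subset\P^{n-1}$, the variety of dimension $n-2$ defined by
\[
P^m_n:=x_1^m+x_2^m+\ldots+x_n^m=0.
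\]
Weil \cite{We} expressed its zeta function by Jacobi sums, and Br\"unjes \cite{Br} did the same for its twisted forms over finite fields containing the $m$-th roots of unity. Br\"unjes' paper begins and ends with the Hodge and Tate conjectures for $X^m_n$, which Shioda \cite{Sh} had proved in many cases. As $X^m_n$ is dominated by a product of Fermat curves, both conjectures are now covered by the recently announced proof of the Hodge conjecture for CM abelian varieties \cite{OAI}.

These results concern cycles with rational coefficients. We are interested in integral coefficients, where the first cycle to study is the diagonal. For $n>m$ the variety $X=X^m_n$ is Fano, and over $\C$ there is a relation
\[
e\cdot\Delta_X=z\times X+\Gamma\quad\text{in }\CH_{n-2}(X\times X),
\]
with $e\geq1$, a zero-cycle $z$, and a cycle $\Gamma$ that does not dominate the second factor. It is the geometric counterpart of the Chevalley--Warning congruence for the forms of $P^m_n$. The least possible $e$ is the \emph{torsion order} $\Tor(X)$. It equals $1$ if $X$ is \emph{stably rational}, i.e.\ if some $X\times\P^s$ is rational.

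For \emph{very general} hypersurfaces a great deal is known. Koll\'ar \cite{Ko} proved irrationality by means of differential forms in characteristic $p$. Totaro \cite{To} combined this with the specialization method of Voisin \cite{Vo} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}, and obtained stable irrationality for $n$ up to about $3m/2$, including some examples over $\Q$. Schreieder \cite{Sc2} enlarged the range exponentially, and Hotchkiss \cite{Ho} has removed the bound on $n$ for $m\geq5$. For quartics see \cite{BBPZ}.

Such theorems do not decide the case of a given equation, and special equations can behave differently. Some smooth cubic threefolds are stably rational \cite{TZ}. Fermat cubics of dimension at least two have torsion order $1$ \cite{CT}, and so do certain Fermat hypersurfaces of arbitrarily high degree, in dimension about twice the degree \cite[\S8.2]{St}. Birational rigidity shows that $X^m_{m+1}$ is irrational for $m\geq4$ (see \cite{dF}), but says nothing about stable rationality. To our knowledge, no Fano Fermat hypersurface was known to be stably irrational.

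Our main result, Theorem \ref{main}, provides such hypersurfaces in every degree $m\geq4$. If $m\geq5$ and $p^a$ exactly divides $m$, then
\[
\boxed{\;m<n\leq m+\frac mp+\ldots+\frac m{p^a}\quad\Longrightarrow\quad p\mid\Tor(X^m_n),\;}
\]
and moreover $2\mid\Tor(X^4_7)$. In these cases $X^m_n$ is not even stably birational to a variety of dimension less than $n-2-a$. The range extends at least to $n=3m/2$ for even $m$, and to $n=2m-1$ if $m$ is a power of $2$.

We follow the strategy of Koll\'ar and Totaro, but cannot choose the equation to suit it. The first difficulty is that $P^m_n$ is a $p^a$-th power modulo $p$. We read it as a ghost component of a sum of Teichm\"uller vectors, and so obtain a model whose special fibre is an integral inseparable cover carrying differential forms. For $a=1$ this is Mori's degeneration \cite{Mo}, which Koll\'ar used. (Witt vectors also occur in \cite{CL}, where they serve as coefficients for cohomology.)

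The second difficulty is that the special fibre can have degenerate and non-isolated singularities. Schreieder \cite{Sc1,Sc2} discovered that an unramified cohomology class remains an obstruction on a very singular variety if it vanishes over the singular locus. We carry this idea over to differential forms, where it becomes an inequality between valuations, and we prove that inequality with Moore determinants.

Section 1 collects the facts on torsion orders that we need, and Section 2 contains the general criterion. In Section 3 we construct the model and the differential forms. Section 4 verifies the criterion and ends with the main theorem. Section 5 discusses the cases that remain open.

\section{Torsion orders}

Varieties are integral, and their ground fields are algebraically closed.

\begin{defi}\label{deftor}
Let $X$ be a proper variety with function field $K$, and let $\delta\in X(K)$ be the point given by the diagonal. For $i\geq0$, let $A_i(X)$ be the quotient of $\CH_0(X_K)$ by the images of the groups $\CH_0(Z_K)$, where $Z\subset X$ runs through the closed subsets of dimension at most $i$. We write $\Tor^{(i)}(X)$ for the order of $\delta$ in $A_i(X)$, and put $\Tor(X):=\Tor^{(0)}(X)$.

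Every positive integer is considered to divide $\infty$. Then $\Tor^{(i+1)}(X)$ divides $\Tor^{(i)}(X)$.
\end{defi}

\begin{reminder}\label{remtor}(Chatzistamatiou--Levine \cite{CL}, Colliot-Th\'el\`ene--Pirutka \cite{CTP})
\begin{enumerate}
\item $\Tor^{(i)}(X)$ does not change under extensions of the algebraically closed ground field \cite[Lemma 1.10]{CL}.
\item Let $R$ be a discrete valuation ring of characteristic zero, and let $\cX/R$ be proper and flat with integral geometric generic fibre $X$ and integral geometric special fibre $Y$. Then $\Tor^{(i)}(Y)$ divides $\Tor^{(i)}(X)$ \cite[Lemma 1.5]{CL}. The fibres may be singular.
\item (Roitman) If $X\subset\P^{n-1}$ is a smooth hypersurface of degree $m<n$, then $\Tor(X)$ divides $m!$ \cite[\S4]{CL}.
\item A smooth projective retract rational complex variety has torsion order $1$ \cite[\S1]{CTP}. Stably rational varieties are retract rational.
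\end{enumerate}
\end{reminder}

\begin{lemma}\label{degree}
Let $X$ be a smooth projective complex variety and $W$ a complex variety of dimension at most $i$. Then $\Tor^{(i)}(X)$ divides the degree of every dominant, generically finite map $W\times\P^s\dashrightarrow X\times\P^t$.
\end{lemma}

\begin{proof}
We may take $W$ smooth and projective. Resolve the map by a smooth projective $T$ with a birational morphism $b:T\to W\times\P^s$ and a morphism $f:T\to X\times\P^t$, say of degree $e$. Choose $w\in\P^s(\C)$ and a dense open $W^\circ\subset W$ such that $b$ is an isomorphism near $W^\circ\times\{w\}$.

Let $K=\C(X)$. By the birational invariance of $\CH_0$, the projective bundle formula and the moving lemma, $\CH_0(T_K)$ is generated by points of $b^{-1}(W^\circ\times\{w\})_K$. So its image in $A_i(X)$ is zero. This image contains $e\delta$, because $f_*f^*(\delta,0)=e\cdot(\delta,0)$.
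\end{proof}

\section{Differential forms and zero-cycles}

Let $k$ be algebraically closed of characteristic $p>0$. All differentials are taken relative to $k$.

\begin{lemmadefi}\label{val}
Let $\cO$ be a discrete valuation ring essentially of finite type over $k$, with fraction field $L$, valuation $v$, uniformizer $\pi$ and residue field $\kappa$. Let $\Lambda^q\subset\Omega^q_L$ be the $\cO$-module generated by the forms $\dlog f_1\wedge\ldots\wedge\dlog f_q$ with $f_i\in L^\times$. For $\alpha\in\Omega^q_L$ put
\[
v(\alpha):=\sup\{s\in\Z\mid\alpha\in\pi^s\Lambda^q\}.
\]
\begin{enumerate}
\item We have $v(f\alpha)=v(f)+v(\alpha)$ and $v(df)\geq v(f)$, as well as $v(\alpha+\beta)\geq\min(v(\alpha),v(\beta))$ and $v(\alpha\wedge\beta)\geq v(\alpha)+v(\beta)$.
\item We have $v(\alpha)>0$ if and only if $\alpha$ lies in $\Omega^q_\cO$ and restricts to zero in $\Omega^q_\kappa$.
\end{enumerate}
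\end{lemmadefi}

\begin{proof}
Part (i) follows from the definition and $df=f\dlog f$. As $k$ is perfect, $\Omega^q_\cO$ is free and embeds into $\Omega^q_L$. The units generate $\cO$ additively, so $\Lambda^q=\Omega^q_\cO+\dlog\pi\wedge\Omega^{q-1}_\cO$. Hence $\pi\Lambda^q=\pi\Omega^q_\cO+d\pi\wedge\Omega^{q-1}_\cO$, which is the kernel of $\Omega^q_\cO\to\Omega^q_\kappa$.
\end{proof}

\begin{defi}
Let $Y$ be a proper $k$-variety and $U\subset Y$ a smooth dense open subset. A \emph{test morphism} is a $k$-morphism $\Spec\cO\to Y$, with $\cO$ as in \ref{val}, which sends the generic point into $U$ and the closed point into $Y\setminus U$. It need not be dominant. A form $\eta\in H^0(U,\Omega^q)$ \emph{vanishes at the boundary} if its pull-back to $L$ satisfies $v(\eta)>0$ for every test morphism.
\end{defi}

\begin{reminder}\label{transfers}(R\"ulling \cite[Theorem 5 and Appendix A]{KSY})
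On smooth separated $k$-schemes, $T\mapsto H^0(T,\Omega^q)$ is a presheaf with transfers. That is, pull-back of forms extends additively and functorially to finite correspondences. By passing to limits, this applies to finitely generated fields $K/k$ and to regular proper curves over them. In particular there are traces $\Tr_{L/K}:\Omega^q_L\to\Omega^q_K$ for all finite extensions, separable or not. For a finite tower $L'/L/K$ and $\alpha\in\Omega^q_L$, functoriality gives
\begin{equation}\label{tower}
\Tr_{L'/K}(\alpha|_{L'})=[L':L]\Tr_{L/K}(\alpha).
\end{equation}
\end{reminder}

\begin{lemma}\label{reciprocity}
Let $K/k$ be finitely generated, $C$ a regular integral proper curve over $K$, and $\alpha\in H^0(C,\Omega^q_{C/k})$. Then for $f\in K(C)^\times$,
\[
\sum_{c\in C}\operatorname{ord}_c(f)\Tr_{\kappa(c)/K}(\alpha|_c)=0,
\]
where $c$ runs through the closed points.
\end{lemma}

\begin{proof}
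We may assume that $f$ defines a finite morphism $C\to\P^1_K$. The transpose of its graph sends $\alpha$ to a form $f_*\alpha\in H^0(\P^1_K,\Omega^q_{\P^1_K/k})=\Omega^q_K$. By functoriality, the sum equals $(f_*\alpha)|_0-(f_*\alpha)|_\infty=0$.
\end{proof}

For $U=Y$, the next proposition is essentially \cite[Lemma 2.2]{To}.

\begin{prop}\label{criterion}
Let $Y$ be a proper $k$-variety, $U\subset Y$ smooth, dense and open, and $q\geq1$. If a non-zero form $\eta\in H^0(U,\Omega^q)$ vanishes at the boundary, then
\[
\boxed{p\mid\Tor^{(q-1)}(Y).}
\]
\end{prop}

\begin{proof}
Let $K=k(Y)$. For a closed point $y\in Y_K$, define $\eta_y\in\Omega^q_{\kappa(y)}$ as the pull-back of $\eta$ along $\Spec\kappa(y)\to Y$ if $y\in U_K$, and as $0$ otherwise. Consider the homomorphism
\[
\lambda:Z_0(Y_K)\longrightarrow\Omega^q_K,\qquad y\mapsto\Tr_{\kappa(y)/K}(\eta_y).
\]

We claim that $\lambda$ factors through $\CH_0(Y_K)$. Let $\nu:C\to Y_K$ be the normalization of an integral closed curve and $f\in K(C)^\times$. If $\nu(C)$ misses $U_K$, then $\lambda(\nu_*\operatorname{div}f)=0$ by definition. Otherwise $\eta$ pulls back to a regular form $\alpha$ on $\nu^{-1}(U_K)$. At each remaining point $c$, the map $\Spec\cO_{C,c}\to Y$ is a test morphism, so $\alpha$ is regular at $c$ and $\alpha|_c=0$ by \ref{val}(ii). Thus $\alpha$ is regular on $C$, and $\alpha|_c$ is the pull-back of $\eta_{\nu(c)}$ for every closed point $c$. Now \eqref{tower} and \ref{reciprocity} give $\lambda(\nu_*\operatorname{div}f)=0$.

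If $y\in Z_K\cap U_K$ with $\dim Z<q$, then $\eta_y$ is pulled back from a finitely generated field of transcendence degree less than $q$ over $k$, and so is zero. Hence $\lambda$ factors through $A_{q-1}(Y)$. Finally, $\lambda(\delta)=\eta\in\Omega^q_K$ has order $p$.
\end{proof}

\section{A $p$-adic model of the Fermat equation}

From now on we write $m=p^ar$ with $a\geq1$ and $p\nmid r$, we put
\[
\sigma:=r(1+p+\ldots+p^a)=m+\frac mp+\ldots+\frac m{p^a},\qquad q:=n-2-a,\qquad y_i:=x_i^r,
\]
and we assume $4\leq m<n\leq\sigma$. Note that $q\geq1$.

Let $k=\bar\F_p$. Let $R$ be the discrete valuation ring obtained from $W(k)$ by adjoining a $p^a$-th root $\varpi_0$ of $p$. For $0\leq j<a$ put $\varpi_j:=\varpi_0^{p^j}$, so that $\varpi_j^{p^{a-j}}=p$.

\begin{reminder}\label{witt}(see \cite[II, \S6]{Se} and \cite[\S1.3]{Go})
\begin{enumerate}
\item On Witt vectors $t=(t_0,\ldots,t_a)$ of length $a+1$, the ghost components $w_s(t)=\sum_{j\leq s}p^jt_j^{p^{s-j}}$ are additive. Together they are bijective when $p$ is invertible. Write $[y]=(y,0,\ldots,0)$ and
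\[
[y_1]+\ldots+[y_n]=(S_0,\ldots,S_a).
\]
Then $S_j\in\Z[y_1,\ldots,y_n]$ is homogeneous of degree $p^j$, and $S_0=\sum y_i$. Applying $w_j$, differentiating and dividing by $p^j$, we get
\begin{equation}\label{ghost}
\sum_{i=1}^ny_i^{p^j-1}dy_i=dS_j+\sum_{l<j}S_l^{p^{j-l}-1}dS_l.
\end{equation}
\item In characteristic $p$, the \emph{Moore determinant}
\[
M(t_1,\ldots,t_{a+1}):=\det\bigl(t_i^{p^j}\bigr)_{1\leq i\leq a+1,\;0\leq j\leq a}
\]
is alternating and $\F_p$-multilinear. Up to a factor in $\F_p^\times$, it is the product of the non-zero $\F_p$-linear forms in the $t_i$, one from each proportionality class. For $J\subset\{1,\ldots,n\}$ with $\#J=a+1$ we put $M_J:=M((y_i)_{i\in J})$. It has degree $\sigma$ in the $x_i$.
\end{enumerate}
\end{reminder}

\begin{propdefi}\label{model}
Let $F=P^m_n+p^aG$, where $G\in p\Z[x_1,\ldots,x_n]$ is homogeneous of degree $m$. Give the $x_i$ weight $1$, and take new variables $z_0,\ldots,z_{a-1}$, with $z_j$ of weight $rp^j$. In the resulting weighted projective space over $R$, define $\cX$ by the equation of Witt vectors
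\begin{equation}\label{eqmodel}
\boxed{\;\sum_{i=1}^n[x_i^r]+(\varpi_0z_0,\ldots,\varpi_{a-1}z_{a-1},G)=(0,z_0^p,\ldots,z_{a-1}^p).\;}
\end{equation}
Then $\cX$ is projective and flat over $R$, and it is covered by the charts $x_h\neq0$. Its generic fibre is the hypersurface $F=0$ in $\P^{n-1}$. Its special fibre is
\begin{equation}\label{eqY}
Y:\qquad S_0=0,\quad S_1=z_0^p,\quad\ldots,\quad S_a=z_{a-1}^p.
\end{equation}
\end{propdefi}

\begin{proof}
The $j$-th component of \eqref{eqmodel} is homogeneous of weight $rp^j$, so $\cX$ is well defined. Since $G$ and the $\varpi_j$ vanish over $k$, the special fibre is \eqref{eqY}.

On the generic fibre we may pass to ghost components. For $s<a$, the component $w_s$ expresses $p^s\varpi_sz_s$ as a polynomial in $x,z_0,\ldots,z_{s-1}$. These equations just eliminate the $z_s$. The component $w_a$ reads
\[
P^m_n+\sum_{j<a}p^j\varpi_j^{p^{a-j}}z_j^{p^{a-j}}+p^aG=\sum_{j<a}p^{j+1}z_j^{p^{a-j}}.
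\]
The two sums cancel, leaving $F=0$.

On both fibres $x=0$ forces $z=0$, so the charts $x_h\neq0$ cover $\cX$. Each chart is defined by $a+1$ equations in $\mathbb A^{n-1+a}_R$. Both fibres have dimension $n-2$, since $Y$ is finite over the hypersurface $\sum x_i^r=0$. Thus the charts are relative complete intersections, and hence flat.
\end{proof}

\begin{lemmadefi}\label{smooth}
Let $U\subset Y$ be the open subset on which $x_1\cdots x_n\neq0$ and at least one $M_J$ is non-zero. On $U$ normalize $x_1=1$. Let $E\subset\cO_U^n$ be the bundle of vectors with coordinate sum zero, and put
\[
\theta_j:=(y_1^{p^j},\ldots,y_n^{p^j})\in E,\qquad\cQ:=E/\langle\theta_0,\ldots,\theta_a\rangle.
\]
Then $Y$ is integral, $U$ is smooth and dense, and $\cQ$ is locally free of rank $q$. The map $(t_i)\mapsto\sum t_i\dlog x_i$ identifies $\cQ$ with a direct summand:
\begin{equation}\label{omega}
\Omega^1_U=\cQ\oplus\cO_U\,dz_0\oplus\ldots\oplus\cO_U\,dz_{a-1}.
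\end{equation}
\end{lemmadefi}

\begin{proof}
By \eqref{eqY}, $Y$ is homeomorphic to the smooth irreducible hypersurface $\sum x_i^r=0$. The latter maps onto the hyperplane $\sum y_i=0$. So at the generic point the $y_i$ span an $\F_p$-space of dimension $n-1\geq a+1$, and $U\neq\emptyset$ by \ref{witt}(ii).

The $M_J$ are the maximal minors of the matrix with rows $\theta_j$. Hence $\cQ$ is locally free of rank $(n-1)-(a+1)=q$. The differentials of the equations \eqref{eqY} are $dS_0,\ldots,dS_a$. By \eqref{ghost} they span the same module as the forms $r\sum_iy_i^{p^j}\dlog x_i$ for $0\leq j\leq a$. This proves \eqref{omega}.

As $q+a=\dim Y$, the scheme $U$ is smooth. So $Y$ is a generically reduced local complete intersection, and therefore reduced.
\end{proof}

\begin{lemmadefi}\label{form}
For each homogeneous $P\in k[x_1,\ldots,x_n]$ of degree $\sigma-n$ there is a form $\eta(P)\in H^0(U,\bigwedge^q\cQ)\subset H^0(U,\Omega^q)$, linear in $P$, with the following property. For every $J$ with $\#J=a+1$ and every $e\notin J$,
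\begin{equation}\label{eqeta}
\boxed{\;\eta(P)=\pm\frac{P\cdot x_1\cdots x_n}{M_J}\bigwedge_{i\notin J\cup\{e\}}\dlog\frac{x_i}{x_e}\qquad\text{on }U\cap\{M_J\neq0\}.\;}
\end{equation}
If $P$ does not vanish identically on $Y$, then $\eta(P)\neq0$.
\end{lemmadefi}

\begin{proof}
Let $\epsilon_1,\ldots,\epsilon_n$ be the standard basis of $\cO_U^n$. The generator $\omega_e:=\bigwedge_{i\neq e}(\epsilon_i-\epsilon_e)$ of $\det E$ is independent of $e$ up to sign. Let $\xi$ be the generator of $\det\cQ$ with $\theta_0\wedge\ldots\wedge\theta_a\wedge\xi=\omega_1$, and put $\eta(P):=Px_1\cdots x_n\,\xi$. From $\theta_j=\sum_{i\neq e}y_i^{p^j}(\epsilon_i-\epsilon_e)$ we get
\[
\theta_0\wedge\ldots\wedge\theta_a\wedge\bigwedge_{i\notin J\cup\{e\}}(\epsilon_i-\epsilon_e)=\pm M_J\,\omega_1,
\]
which gives \eqref{eqeta}. The fraction in \eqref{eqeta} has degree zero, so the formula holds for any normalization of the coordinates.
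\end{proof}

\section{The torsion order of the Fermat hypersurface}

We keep the notation of Section 3 and first attach some numbers to a test morphism.

\begin{defi}\label{minima}
Let $\Spec\cO\to Y$ be a test morphism. Represent it by coordinates $x_i,z_j\in\cO$ with $x_h=1$ for some $h$. Let $V\subset\cO$ be the $\F_p$-span of the $y_i$. Since the generic point maps to $U$, all $x_i$ are non-zero and $d:=\dim V\geq a+1$.

Choose a basis $\ell_1=1,\ell_2,\ldots,\ell_d$ of $V$ adapted to the filtration by $v$. This means that $v_s:=v(\ell_s)$ satisfies $0=v_1\leq\ldots\leq v_d$ and
\[
v\Bigl(\sum\gamma_s\ell_s\Bigr)=\min\{v_s\mid\gamma_s\neq0\}\qquad(\gamma_s\in\F_p).
\]
The $v_s$ do not depend on the choice of basis. For $1\leq t\leq a$ put
\[
u_t:=v_{t+1}-v_t\geq0,\qquad c_t:=q+1-t-r\,\frac{p^{a+1-t}-1}{p-1}.
\]
The integers $c_t$ depend only on $m$, $n$ and $p$.
\end{defi}

\begin{lemma}\label{estimate}
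In the situation of \ref{minima}, the following hold for every $P$ as in \ref{form}.
\begin{enumerate}
\item $r\,v(\eta(P))\geq r\,v(P)+\sum_{t=1}^ac_tu_t$.
\item If $r=1$ and some $x_g$ is not a unit, then $v(\eta(P))\geq v(P)+u_1+\sum_{t=1}^ac_tu_t$.
\item If all $u_t$ are zero, then $v(\eta(P))>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ be a set of $q$ indices. Because $d\ell_1=0$, the form $\bigwedge_{i\in I}dy_i$ is an $\F_p$-linear combination of products of $q$ distinct forms among $d\ell_2,\ldots,d\ell_d$. By \ref{val}(i),
\[
v\Bigl(\bigwedge_{i\in I}dy_i\Bigr)\geq\sum_{s=2}^{q+1}v_{\min(s,a+1)}\geq\sum_{t=1}^a(q+1-t)u_t.
\]
Put $\beta_I:=\bigwedge_{i\in I}\dlog x_i$. Then $v(\beta_I)\geq0$ and $\bigwedge_{i\in I}dy_i=r^q\bigl(\prod_{i\in I}y_i\bigr)\beta_I$. So for $I\cap J=\emptyset$,
\[
r\,v(x_1\cdots x_n\,\beta_I)\geq\sum_{i=1}^nv(y_i)+v(\beta_I)\geq\sum_{i\in J}v(y_i)+v\Bigl(\bigwedge_{i\in I}dy_i\Bigr).
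\]
The wedge product in \eqref{eqeta} is a sum of such forms $\pm\beta_I$. For every $J$ with $M_J\neq0$ in $L$ we therefore have
\begin{equation}\label{basic}
r\,v(\eta(P))\geq r\,v(P)+\sum_{t=1}^a(q+1-t)u_t+\sum_{i\in J}v(y_i)-r\,v(M_J).
\end{equation}

It remains to choose $J$. Among the linear factors of $M(\ell_1,\ldots,\ell_{a+1})$, exactly $p^{a+1-s}$ have their first non-zero coefficient at $\ell_s$. So this determinant has valuation
\[
\mu:=\sum_{s=1}^{a+1}p^{a+1-s}v_s=\sum_{t=1}^a\frac{p^{a+1-t}-1}{p-1}\,u_t.
\]
It is an $\F_p$-linear combination of the $M_J$, so $v(M_J)\leq\mu$ for some $J$. With \eqref{basic} this proves (i).

For (ii), choose the adapted basis so that $y_g=\ell_s$ for some $s\geq2$. If $s\leq a+1$, expand the arguments of $M(\ell_1,\ldots,\ell_{a+1})$ other than $y_g$ in terms of the $y_i$. This gives a set $J\ni g$ with $v(M_J)\leq\mu$, and we have $v(y_g)\geq v_2=u_1$. If $s>a+1$, do the same with $M(\ell_1,\ldots,\ell_a,y_g)$. This gives $J\ni g$ with $v(M_J)\leq\mu-v_{a+1}+v(y_g)$. In both cases $v(M_J)-v(y_g)\leq\mu-u_1$, and \eqref{basic} yields (ii).

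In (iii) we have $\mu=0$, so some $M_J$ is a unit. Since the closed point does not map to $U$, some $x_i$ is not a unit. Then \eqref{eqeta} gives $v(\eta(P))\geq v(x_1\cdots x_n)>0$.
\end{proof}

\begin{prop}\label{vanishing}
Assume $m\geq5$ or $(m,n)=(4,7)$. Then $U$ carries a non-zero form of degree at least $q$ that vanishes at the boundary.
\end{prop}

\begin{proof}
We have
\[
c_1=n-a-2-\frac{m-r}{p-1},\qquad c_{t+1}-c_t=rp^{a-t}-1\geq0.
\]
In each of three cases we specify a form and then consider an arbitrary test morphism.

\medskip
\noindent\emph{Case 1: $p$ is odd.}
Take $\eta:=\eta(x_1^{\sigma-n})$. From $n\geq m+1$ and $m\geq\max(5,3^a)$ we get
\[
c_1\geq\frac{m+r}2-a-1>0.
\]
So all $c_t$ are positive, and $v(\eta)>0$ by \ref{estimate}(i) and (iii).

\medskip
\noindent\emph{Case 2: $p=2$ and $(m,n)\neq(8,9),(8,10)$.}
The polynomial $B:=x_1x_2(y_1+y_2)$ has degree $r+2$ and does not vanish identically on $Y$. One of $y_1$, $y_2$, $y_1+y_2$ lies in the hyperplane $\langle\ell_2,\ldots,\ell_d\rangle$ of the $\F_2$-space $V$. Hence
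\begin{equation}\label{eqB}
r\,v(B)\geq u_1.
\end{equation}
Put $c:=\lfloor(\sigma-n)/(r+2)\rfloor$ and $\eta:=\eta\bigl(B^cx_1^{\sigma-n-c(r+2)}\bigr)$. By \ref{estimate}(i),
\[
r\,v(\eta)\geq(c_1+c)u_1+\sum_{t\geq2}c_tu_t.
\]
If $a\geq2$, then $c_2=n-m/2+r-a-3$ is positive. Indeed, it equals $1$ for $(m,n)=(4,7)$, it equals $n-9$ for $m=8$, and otherwise it is at least $m/2+r-a-2>0$. In view of \ref{estimate}(iii), we may therefore assume $u_1>0$.

For fixed $m$, the integer $c_1+c$ is non-decreasing in $n$. At $n=m+1$ it equals
\[
\Bigl\lfloor\frac{m-r-1}{r+2}\Bigr\rfloor+r-a-1.
\]
For $r\geq3$ this is positive, since $\frac{m-r-1}{r+2}\geq\frac{3\cdot2^a-4}5\geq a-1$. For $r=1$ and $a\geq5$ it is $\lfloor(2^a-2)/3\rfloor-a>0$. For the remaining degrees we compute:
\[
\begin{array}{c|ccccc}
(m,n)&(4,7)&(8,11)&(8,12)&(16,17)&(16,18)\\\hline
c_1&0&-1&0&-4&-3\\
c&0&1&1&4&4
\end{array}
\]
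So $c_1+c>0$, and we are done, unless $(m,n)$ is $(4,7)$, $(8,11)$ or $(16,17)$.

In these three cases $c_1+c=0$, $r=1$ and $n$ is odd. As $u_1>0$, the residues of the $x_i$ lie in $\F_2$. Their sum is zero, so at least one of them vanishes. Thus \ref{estimate}(ii) applies and gives $v(\eta)\geq u_1>0$.

\medskip
\noindent\emph{Case 3: $m=8$ and $n\in\{9,10\}$.}
Here $r=1$, $a=3$ and $\sigma=15$. Put $P:=B$ if $n=9$ and $P:=(x_1+x_2)^2$ if $n=10$, and consider the $(q+2)$-form
\[
\eta:=\eta(Px_h^3)\wedge d\Bigl(\frac{z_0}{x_h}\Bigr)\wedge d\Bigl(\frac{z_1}{x_h^2}\Bigr).
\]
It is non-zero by \eqref{omega}. It does not depend on $h$, because sections of $\bigwedge^q\cQ$ have zero product with every $\dlog(x_i/x_h)$. So we may take $h$ as in \ref{minima}, and then
\[
v(\eta)\geq v(\eta(Px_h^3))+w,\qquad\text{where }w:=v(dz_0\wedge dz_1)\geq0.
\]
The triple $(c_1,c_2,c_3)$ is $(-3,0,1)$ for $n=9$ and $(-2,1,2)$ for $n=10$.

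Suppose first that $u_1=0$. Then $v(\eta(Px_h^3))\geq0$ by \ref{estimate}, with strict inequality if also $u_2=0$. If $u_2>0$, the residues of the $x_i$ lie in the $\F_2$-span of $1$ and the residue of $\ell_2$. By \eqref{eqY}, the residues of $z_0$ and $z_1$ then lie in a field of transcendence degree at most one over $k$. So $dz_0\wedge dz_1$ restricts to zero in $\Omega^2_\kappa$, and $w>0$ by \ref{val}(ii). Either way $v(\eta)>0$.

Now suppose that $u_1>0$. We claim that
\begin{equation}\label{eqw}
w\geq\tfrac32u_1.
\end{equation}
Write $x_i=b_i+\varepsilon_i$ with $b_i\in\F_2$ and $v(\varepsilon_i)\geq u_1$. Then $\sum b_i=0$ and $\sum\varepsilon_i=0$. Let $D_j$ be the differential of $S_j$ at $b$, a linear form over $\F_2$. By \eqref{eqY}, the elements $z_j':=z_j+S_{j+1}(b)$ satisfy
\[
(z_j')^2=D_{j+1}(\varepsilon)+(\text{terms of valuation}\geq2u_1).
\]
In particular $v(z_j')\geq u_1/2$. By \eqref{ghost}, the forms $D_0,D_1,D_2$ lie in the span of the two linear forms with coefficient vectors $(1,\ldots,1)$ and $(b_1,\ldots,b_n)$. So some non-trivial $\F_2$-combination of $D_1$ and $D_2$ is a multiple of $D_0$, and hence vanishes on $\varepsilon$. The corresponding combination $z'$ of $z_0'$ and $z_1'$ has $v(z')\geq u_1$. Since $dz_0\wedge dz_1=dz'\wedge dz_j'$ for $j=0$ or $j=1$, we obtain \eqref{eqw}.

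If some $x_g$ is not a unit, then \ref{estimate}(ii), \eqref{eqB} and \eqref{eqw} give
\[
v(\eta)\geq
\begin{cases}
(1+1-3+\frac32)\,u_1&\text{for }n=9,\\
(1-2+\frac32)\,u_1&\text{for }n=10,
\end{cases}
\]
and both bounds equal $u_1/2>0$. Otherwise all $b_i$ are $1$, which forces $n=10$. Then $v(P)\geq2u_1$, and \ref{estimate}(i) gives $v(\eta)\geq(2-2+\frac32)u_1>0$.
\end{proof}

The primes not dividing $m$ are excluded by an elementary argument, for which we claim no novelty; compare \cite{CT} and \cite[\S8]{St}.

\begin{lemma}\label{upper}
For all $n>m\geq2$, the torsion order of $X=X^m_n$ over $\C$ divides a power of $m$.
\end{lemma}

\begin{proof}
The group $H:=\mu_m^n$ acts on $X$ and hence on $A_0(X)$. For a non-empty proper subset $I\subset\{1,\ldots,n\}$, let $H_I\cong\mu_m$ be the subgroup that multiplies the coordinates in $I$ by a common root of unity. Let $N_I\in\Z[H]$ be the sum of its elements.

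Write $\delta=(x_I,x_{I^c})$. The line of points $(sx_I,tx_{I^c})$ meets $X_K$ in the scheme $s^m=t^m$, which is the orbit $H_I\delta$. This line is rationally equivalent in $\P^{n-1}_K$ to a line defined over $\C$. Hence $N_I\delta=0$ in $A_0(X)$.

It suffices to show that the $N_I$ generate the unit ideal of $\Z[\frac1m][H]$. A homomorphism from this ring to an algebraically closed field is given by a character $(b_1,\ldots,b_n)\in(\Z/m\Z)^n$. Two of the $m+1$ partial sums $0,\,b_1,\,\ldots,\,b_1+\ldots+b_m$ agree. So $\sum_{i\in I}b_i=0$ for some non-empty $I\subset\{1,\ldots,m\}$. Then $N_I$ maps to $m\neq0$.
\end{proof}

We can now state and prove the main result.

\begin{thm}\label{main}
Let $p$ be a prime factor of $m$, and let $p^a$ be the largest power of $p$ dividing $m$. Assume
\[
m\geq5\quad\text{and}\quad m<n\leq m+\frac mp+\ldots+\frac m{p^a},
\]
or $(m,n)=(4,7)$. Let $X\subset\P^{n-1}_\C$ be the Fermat hypersurface $X^m_n$, or more generally a smooth hypersurface defined by a form $F\in\Z[x_1,\ldots,x_n]$ of degree $m$ with $F\equiv P^m_n\pmod{p^{a+1}}$. Then
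\[
\boxed{p\mid\Tor^{(n-3-a)}(X)\quad\text{and hence}\quad p\mid\Tor(X).}
\]
Moreover:
\begin{enumerate}
\item $X$ has no integral decomposition of the diagonal, and is neither stably rational nor retract rational.
\item $X$ is not stably birational to any variety of dimension less than $n-2-a$.
\item Every dominant rational map $\P^{n-2}\dashrightarrow X$ has degree divisible by $p$.
\item For $m\geq5$, the primes dividing $\Tor(X^m_{m+1})$ are exactly those dividing $m$. For a prime $p\geq5$ we have $\Tor(X^p_{p+1})=p$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $F=P^m_n+p^aG$ and take the model $\cX$ of \ref{model}. Its special fibre $Y$ is integral by \ref{smooth}. Propositions \ref{vanishing} and \ref{criterion} show that $p$ divides $\Tor^{(i)}(Y)$ for some $i\geq q-1=n-3-a$, and therefore for $i=q-1$. By \ref{remtor}(ii), the same holds for the geometric generic fibre of $\cX$. This fibre and $X$ come from the same variety over $\bar\Q$, so \ref{remtor}(i) gives the boxed statement.

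Now (i) follows from \ref{remtor}(iv), and (ii) and (iii) follow from \ref{degree}. For $n=m+1$ the hypothesis holds for every prime factor of $m$. Together with \ref{upper} this gives the first assertion of (iv). The second follows from it, since $\Tor(X^p_{p+1})$ divides $p!$ by \ref{remtor}(iii).
\end{proof}

\begin{example}
The theorem shows that the following Fano Fermat hypersurfaces are stably irrational:
\[
\begin{array}{c|ccccccccc}
\text{degree}&4&5&6&7&8&9&10&12&16\\\hline
\text{dimension}&5&4&5\text{--}7&6&7\text{--}13&8\text{--}11&9\text{--}13&11\text{--}19&15\text{--}29
\end{array}
\]
The quintic fourfold $x_1^5+\ldots+x_6^5=0$ has torsion order exactly $5$. Neither it nor the quartic fivefold $x_1^4+\ldots+x_7^4=0$ is stably birational to a surface.
\end{example}

\section{Remarks and open problems}

The conclusions of Theorem \ref{main} are geometric. In the stated range they therefore apply to every form of $P^m_n$ over a field of characteristic zero, that is, to all the generalized trace forms classified in \cite{Br}. None of these hypersurfaces becomes stably rational over any field extension.

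Apart from the conic, three pairs $(m,n)$ with $m<n\leq\sigma$ are not covered. The first is $(3,4)$. There $c_1=0$, and the Fermat cubic surface is rational, so the restriction on $m$ cannot simply be dropped. The other two are $(4,5)$ and $(4,6)$. Our estimates fail for them, and we do not know whether the Fermat quartic threefold and fourfold have a decomposition of the diagonal.

We also do not know whether the upper bound is sharp. By \ref{upper}, only the primes dividing $m$ matter, so the question is:
\begin{quote}
Is $\Tor(X^m_n)$ prime to $p$ whenever $p^a$ exactly divides $m$ and $n>m+m/p+\ldots+m/p^a$?
\end{quote}
Some upper bound on $n$ is necessary, by \cite{CT} and \cite[\S8.2]{St}. A first case to decide is the Fermat quintic fivefold, whose torsion order is $1$ or $5$.

Finally, the homomorphism $\lambda$ in \ref{criterion} takes values in a group killed by $p$, so it cannot detect higher powers of $p$. Chatzistamatiou and Levine \cite{CL} detect such powers on very general hypersurfaces with de Rham--Witt forms. It would be interesting to know whether $m$ itself divides $\Tor(X^m_{m+1})$ for all $m\geq5$.

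\end{document}
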